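\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\pa}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\om}{\Omega}
\newcommand{\ep}{\epsilon}

\title{Nonrigidity of slit ovaloids\\ and a question of Hilbert and Cohn-Vossen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}
This paper is concerned with how much must be removed from an ovaloid
$S$, a closed $C^\infty$ surface of positive curvature in $\R^3$, before
the rest can be bent. A bending here is a continuous family of exact
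isometric immersions. Hilbert and Cohn-Vossen \cite[\S 32]{HCV} noted
that any hole is enough, and asked whether a slit, or even the removal
of isolated points, would do. We prove that every slit is enough. The
slit may be any compact connected set with more than one point, however
small or irregular. When it is a smooth arc, the surface can be bent
without self-intersections. In the opposite direction, we prove that if
a compact set $E$ has zero length, then every injective isometric
immersion of $S\setminus E$ comes from an isometry of $\R^3$. Zero
length cannot be replaced by total disconnectedness: every ovaloid
contains a Cantor set of Hausdorff dimension one whose complement bends
without self-intersections.

The rigidity of ovaloids is due to Cohn-Vossen \cite{CV}, and that of
general closed convex surfaces to Pogorelov \cite{POGO}. For convex
surfaces with holes and for infinitesimal bendings, see \cite{POGO},
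\cite{SPIVAK}, \cite{VEKUA}. Greene and Wu \cite{GW1}, \cite{GW2}
answered the question about points by showing that an ovaloid with
finitely many punctures is rigid among embedded surfaces. Our rigidity
theorem extends this from finite sets to sets of zero length. Such sets
also occur in rigidity theorems for surfaces in hyperbolic space that
are assumed to be convex; see \cite{ZHAO} and the work of Luo, Luo and
Rao described there. As for slits, special bendings of the round sphere
cut along an arc of a great circle are classical (see Remark 4.1). We
know of no earlier solution for a general ovaloid or a general slit.

The method comes from Meziani's construction \cite{MEZ} of infinitesimal
bendings of surfaces with planar points. He uses a global first integral
of the complex asymptotic directions to obtain a Bers--Vekua equation,
and then factors a holomorphic function $H$ out of the unknown. This
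changes a coefficient only by the bounded factor $\ov H/H$. We apply the
same idea to the nonlinear Gauss--Codazzi system, with two first
integrals, one for the closed surface and one for the slit surface. The
factor $H$ built from them removes the topological obstruction that
makes $S$ rigid. The Cantor set is obtained by extending bendings
along arcs again and again, following a scheme used for minimal
surfaces by Forstneri\v c \cite{FORST}.

\section{The Gauss--Codazzi equations in terms of the asymptotic directions}
In this section we reduce the construction of isometric immersions to
one complex equation.

Let $R:S\to\R^3$ be the position vector of the ovaloid. We orient $S$ by
its inner unit normal $N$. The fundamental forms are denoted by $g$ and
$h$, so $h$ is positive definite. A \emph{bending} of an open set
$\om\subset S$ is a family of $C^\infty$ maps $X_t:\om\to\R^3$,
$0\le t\le t_0$, with
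\[
dX_t^2=g,\qquad X_0=R,
\]
which is continuous in $t$ for $C^2$ convergence on compact sets. It is
\emph{trivial} if every $X_t$ is the restriction of an isometry of
$\R^3$. It is \emph{simple} if every $X_t$ is injective. The
\emph{length} of a set is its one dimensional Hausdorff measure.

In positively oriented coordinates, the complex asymptotic directions
are spanned by
\begin{equation}\label{L}
L=h_{22}\,\pa_1+\Big(-h_{12}+i\sqrt{h_{11}h_{22}-h_{12}^2}\Big)\pa_2
\end{equation}
and by $\ov L$. The solutions of $Lz=0$ with $dz\ne0$ are the isothermal
coordinates of $h$. They make $S$ a Riemann surface, and the
uniformization theorem gives a global first integral
$Z:S\to\C\cup\{\infty\}$ which is a diffeomorphism. We will use the
following classical facts (see \cite{VEKUA} and
\cite[Appendix C]{MS}). Recall that functions of class $W^{1,4}$ are
H\"older continuous.

\begin{prop}\label{linear}
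Let $\ov\pa+a$ act on the sections of a holomorphic line bundle of
degree $d$ over the Riemann sphere, where $a$ is a bounded measurable
$\R$-linear term of order zero. Then $\ov\pa+a:W^{1,4}\to L^4$ is a
Fredholm operator of real index $2d+2$. If $d<0$, it is injective. If
$d=0$, the nonzero elements of its kernel vanish nowhere, and for every
point $p$ the map $w\mapsto(\ov\pa w+a(w),w(p))$ is an isomorphism.
\end{prop}

\begin{proof}
The term $a$ is compact, so the index is that of $\ov\pa$. By the
similarity principle, a nonzero solution has isolated zeros of positive
order. These orders add up to $d$, and the remaining statements follow.
\end{proof}

In a local first integral $z$ we have $h=2\lambda\,dz\,d\ov z$ with
$\lambda>0$. For a quadratic differential $Q=q\,dz^2$, not necessarily
holomorphic, put
\[
|Q|=\frac{|q|}{\lambda},\qquad \rho=\sqrt{1+|Q|^2},\qquad
h_Q=\rho h+Q+\ov Q .
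\]
The form $h_Q$ is positive definite and has the same determinant as $h$.
Let $\Gamma$ denote the Christoffel symbols of $g$, and set
$A=-\Gamma^z_{z\ov z}$ and $B=\Gamma^{\ov z}_{zz}$. These two
coefficients transform as tensors under holomorphic changes of $z$.
Hence
\[
\cD Q=(q_{\ov z}+Aq+B\ov q)\,d\ov z\otimes dz^2
\]
is defined on all of $S$. It is an operator of the above type with
$d=-4$, so it is injective and has index $-6$.

\begin{prop}\label{GC}
Let $\om\subset S$ be a simply connected domain, and let
$Q\in W^{1,4}_{\rm loc}(\om)$ satisfy
\begin{equation}\label{main}
\cD Q=\lambda\rho_z\,d\ov z\otimes dz^2 .
\end{equation}
Then $Q$ is $C^\infty$, and $h_Q$ is the second fundamental form of an
isometric immersion $X:\om\to\R^3$. This immersion is the restriction
of an isometry of $\R^3$ only if $Q\equiv0$.
\end{prop}

\begin{proof}
Up to a constant factor, the principal symbol of the quasilinear system
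\eqref{main} is
$\dot q\mapsto\xi\dot q-\ov\xi\,{\rm Re}(\ov q\dot q)/(\lambda\rho)$.
It is invertible for $\xi\ne0$ because $|q|<\lambda\rho$. Since $q$ is
H\"older continuous, Schauder theory shows that it is smooth.

The form $h_Q$ satisfies the Gauss equation. Its Codazzi equation is
\[
q_{\ov z}-(\lambda\rho)_z=\Gamma^z_{z\ov z}\,q-\Gamma^{\ov z}_{zz}\,\ov q
+(\Gamma^{\ov z}_{z\ov z}-\Gamma^z_{zz})\lambda\rho .
\]
The Codazzi equation of $h$ is
$-\lambda_z=(\Gamma^{\ov z}_{z\ov z}-\Gamma^z_{zz})\lambda$. Subtracting
$\rho$ times the second equation from the first gives \eqref{main}.
Bonnet's theorem now provides $X$. Finally, $h_Q=\pm h$ only when $Q=0$.
\end{proof}

We always normalize $X$ by $X=R$ and $dX=dR$ at a base point. A family
of solutions $Q_t$ with $Q_0=0$, continuous in $t$ for the uniform norm,
then gives a bending. The same computation shows that $\cD Q=0$ is the
Codazzi equation of the form $Q+\ov Q$.

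\section{Solvability on the complement of a slit}
We first solve \eqref{main} with no assumption on the regularity of the
boundary. The derivative of the Riemann map is then not under control.
For this reason the unknown will be split into two terms, each estimated
with respect to its own first integral.

\begin{prop}\label{rough}
Let $\om\subset S$ be a simply connected domain whose complement has
more than one point. For small $|t|$, equation \eqref{main} has
solutions $Q_t$ on $\om$, continuous in $t$ for the uniform norm, such
that
\[
C^{-1}|t|\le|Q_t|\le C|t|\qquad\mbox{on }\om .
\]
\end{prop}

\begin{proof}
By the Riemann mapping theorem, $L$ has a first integral $\zeta$ that
maps $\om$ diffeomorphically onto the unit disc $\D$. Let
$p=\zeta^{-1}(0)$, and choose $Z$ with $Z(p)=\infty$. The differential
$dZ^2$ has a pole of order four at $p$ and no zeros. Therefore
\[
H=\zeta^4\,dZ^2
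\]
is holomorphic and nowhere zero on $\om$. The function $m=|H|^2$ is
smooth, and it lies between two positive constants. Outside a
neighborhood of $p$ we have
$\pa m=m\,(\pa\log|dZ^2|^2+4\,d\zeta/\zeta)$. Thus
\[
\pa m=\theta_1+\theta_2 ,
\]
where the $(1,0)$-form $\theta_1$ is bounded for the metric $h$, and
$\theta_2$ is a bounded multiple of $d\zeta$.

We look for $Q=tHw$, where $w$ is a function. Write $H=H_0\,dz^2$
locally, and define
\[
a(w)=\Big(Aw+B\frac{\ov{H_0}}{H_0}\,\ov w\Big)d\ov z,\qquad
\nu(f\,dz)=\frac{\lambda}{H_0}f\,d\ov z .
\]
The term $a$ is bounded, and we extend it by zero to $S$. The map $\nu$
has pointwise norm $m^{-1/2}$ for every conformal metric. In particular
it is bounded both for $h$ and for $|d\zeta|^2$. Equation \eqref{main}
holds if
\begin{equation}\label{weq}
\ov\pa w+a(w)=\frac{t}{2\rho}\,\nu\big(\pa(m|w|^2)\big),\qquad
\rho=\sqrt{1+t^2m|w|^2}.
\end{equation}

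Identify $\om$ with $\D$ by means of $\zeta$, and put
\[
w=w_1+w_2,\qquad w_1\in W^{1,4}(S),\quad w_2\in W^{1,4}(\D).
\]
For $j=1,2$, let
\[
F_j=\frac1{2\rho}\,\nu\big(m\ov w\,\pa w_j+mw\,\pa\ov{w_j}
+|w|^2\theta_j\big).
\]
The right side of \eqref{weq} is $t(F_1+F_2)$. The linear map
$(w_1,w_2)\mapsto w$ is bounded into $L^\infty(\om)$. It follows that
$F_1$, extended by zero, is a smooth function of $(t,w_1,w_2)$ with
values in $L^4(S)$. Likewise $F_2$, written in the coordinate $\zeta$,
is a smooth function with values in $L^4(\D)$.

Let $\mathcal C:L^4(\D)\to W^{1,4}(\D)$ be the Cauchy transform, which
is a right inverse of $\ov\pa$. Consider the system
\begin{equation}\label{split}
\left\{\begin{array}{l}
\ov\pa w_1+a(w_1)+a(w_2)=tF_1\quad\mbox{on }S,\qquad w_1(p)=1,\\[2pt]
w_2=t\,\mathcal CF_2\quad\mbox{on }\D .
\end{array}\right.
\end{equation}
Every solution of \eqref{split} gives a solution of \eqref{weq}. At
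$t=0$ the system is linear and triangular, and it is invertible by
Proposition \ref{linear} with $d=0$. Its solution has $w_2=0$, and $w_1$
has no zero on $S$. The implicit function theorem solves \eqref{split}
for small $|t|$, with $|w|$ between two positive constants.
\end{proof}

For a smooth slit we can also prescribe, to first order, the jump of $Q$
between the two lips. Let $\gamma:[0,\ell]\to S$ be a $C^\infty$ simple
arc of unit speed, and put $\sigma(s)=s(\ell-s)$. Let
$\Phi=(T,n,N)\in SO(3)$ be its Darboux frame and $k_g$ its geodesic
curvature. With the notation $\widehat\omega v=\omega\times v$, we have
\begin{equation}\label{frame}
\Phi'=\Phi\widehat\omega,\qquad \omega=\big(h(T,n),\,-h(T,T),\,k_g\big).
\end{equation}
We use Fermi coordinates $(s,r)$ along a slight extension of $\gamma$,
with $\pa_r=n$ on $\gamma$. The signs $\pm$ refer to the sides
$\pm r>0$.

Let $\cJ$ be the space of smooth maps
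$\delta=(\delta_1,\delta_2,0):[0,\ell]\to\R^3$ that vanish at both ends.
Each $\delta\in\cJ$ determines a quadratic differential $j$ along
$\gamma$ by
\[
(j+\ov j)(T,n)=\delta_1,\qquad -(j+\ov j)(T,T)=\delta_2 .
\]
Fix a trivialization near $\gamma$ and a cutoff function $\chi(r)$ with
small support, equal to $1$ near $0$. Define $J(\delta)=\chi(r)j(s)$ for
$0\le s\le\ell$, $r>0$, and $J(\delta)=0$ elsewhere. On
$S\setminus\gamma$ this differential is locally Lipschitz, with bounded
derivatives. Its jump across $\gamma$ is $j$. All derivatives below are
taken on $S\setminus\gamma$. Finally, set
\[
\Lambda\delta=\Big(\int_0^\ell\Phi\delta\,ds,\
\int_0^\ell R\times\Phi\delta\,ds\Big)\in\R^6 .
\]

\begin{prop}\label{jump}
Let $\delta^0\in\cJ$ satisfy $\Lambda\delta^0=0$. For small $|t|$,
equation \eqref{main} has solutions
\[
Q_t=J(t\delta^0+\ep_t)+P_t\qquad\mbox{on }S\setminus\gamma,
\]
depending smoothly on $t$, where $\ep_t\in\cJ$,
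$|\ep_t|\le Ct^2\sigma$ and $\|P_t\|_{W^{1,4}(S)}\le C|t|$.
\end{prop}

\begin{proof}
We first show that, for $P\in W^{1,4}(S)$,
\begin{equation}\label{nec}
\cD(J(\delta)+P)=0\quad\Longrightarrow\quad\Lambda\delta=0 .
\end{equation}
Let $Q=J(\delta)+P$ and $k=Q+\ov Q$. In a positive orthonormal tangent
frame $E_1,E_2$, define the $\R^3$-valued form
$\eta=k(\cdot,E_2)E_1-k(\cdot,E_1)E_2$. It does not depend on the frame.
The tangential part of $d\eta$ vanishes by the Codazzi equation of $k$.
The normal part is $h_{11}k_{22}-2h_{12}k_{12}+h_{22}k_{11}$, which
vanishes because $k$ is trace free with respect to $h$. The form
$R\times\eta$ is also closed, since $k$ is symmetric. The jump of
$\eta(T)$ across $\gamma$ is $\Phi\delta$. Stokes' theorem on
$S\setminus\gamma$ gives \eqref{nec}.

Next, $\Lambda$ is onto. Indeed, suppose that $(b_1,b_2)\in\R^6$ is
orthogonal to its range. Then $b_1+b_2\times R=\phi N$ along $\gamma$
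for some function $\phi$. Differentiating and taking the product with
$T$, we get $\phi\,h(T,T)=0$. So $\phi=0$ and $b_2\times T=0$. Since $T$
is not constant, $b_2=0$, and then $b_1=0$.

Choose a six dimensional subspace $\cJ_0\subset\cJ$ on which $\Lambda$
is bijective. The operator
\[
\cJ_0\times W^{1,4}(S)\to L^4(S),\qquad(\ep,P)\mapsto\cD(J(\ep)+P)
\]
has index zero. It is injective by \eqref{nec} and the injectivity of
$\cD$ on $W^{1,4}(S)$. Hence it is an isomorphism. For
$Q=J(t\delta^0+\ep)+P$, the right side of \eqref{main} is a smooth
$L^4$-valued function of $(t,\ep,P)$ that vanishes to second order at
the origin. The implicit function theorem gives $\ep_t\in\cJ_0$ and
$P_t$, both zero at $t=0$. Differentiate the equation at $t=0$ and apply
\eqref{nec}. We find $\Lambda(\delta^0+\dot\ep_0)=0$, so $\dot\ep_0=0$.
The bound on $\ep_t$ follows, because every element of $\cJ_0$ is
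$O(\sigma)$.
\end{proof}

\section{Extension of bendings along arcs}
The results of this section are needed only for the Cantor set. The
first is a local version, with a parameter, of the iteration of Weyl and
Nirenberg \cite{NIR}. Its linear step uses the unknown $LX\cdot U$ of
\cite{MEZ}.

\begin{prop}\label{open}
Let $V\subset S$ be open and not dense, and let $M\subset V$ be compact.
Let $X_t:V\to\R^3$, $0\le t\le1$, be a smooth family of immersions with
positive definite second fundamental forms. There are a neighborhood
$V'$ of $M$ and constants $c,C>0$ with the following property. For every
smooth family of symmetric tensors $k_t$ with $\|k_t\|_{C^3(V)}\le c$,
there is a smooth family $U_t:V'\to\R^3$ such that
\[
d(X_t+U_t)^2=dX_t^2+k_t,\qquad
\|U_t\|_{C^{2,1/2}(V')}\le C\|k_t\|_{C^3(V)} .
\]
\end{prop}

\begin{proof}
Regard $V$ as a bounded open subset of the plane. In this proof $h$,
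$N$, $\nabla$ and the field $L$ of \eqref{L} belong to $X=X_t$. Put
$u=dX\cdot U$ and $\phi=N\cdot U$. The linear equation
$2\,dX\cdot dU=f$ becomes
\begin{equation}\label{lin}
\nabla_iu_j+\nabla_ju_i-2\phi h_{ij}=f_{ij}.
\end{equation}
The real form $u$ is determined by $w=u(L)$. Since $h(L,L)=0$, the
$(L,L)$ component of \eqref{lin} has the form
\begin{equation}\label{vek}
Lw+a_1w+a_2\ov w=\tfrac12f(L,L)
\end{equation}
with smooth coefficients. The $(L,\ov L)$ component then determines
$\phi$.

After shrinking $V$, extend $h$ to a metric on the plane that is
Euclidean near infinity, and extend $a_1,a_2$ with compact support, all
smoothly in $t$. Fix $\chi\in C_0^\infty(V)$ equal to $1$ near $M$, and
let $f$ be supported in ${\rm supp}\,\chi$. By Proposition \ref{linear},
equation \eqref{vek} has a unique solution on the sphere with
$w(\infty)=0$. By Schauder theory, the resulting map
$f\mapsto(u,\phi)$ is bounded from $C^{1,1/2}$ to
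$C^{2,1/2}\times C^{1,1/2}$, and it depends smoothly on $t$.

To gain a derivative for $\phi$, apply the operator
\[
\cR f=\pa_2^2f_{11}-2\pa_1\pa_2f_{12}+\pa_1^2f_{22}
\]
to \eqref{lin}. The third derivatives of $u$ cancel. We obtain an
expression for
$h_{22}\pa_1^2\phi-2h_{12}\pa_1\pa_2\phi+h_{11}\pa_2^2\phi$ in terms of
$\cR f$, the derivatives of $u$ of order at most two, and those of
$\phi$ of order at most one. Interior estimates show that the solution
$U=\mathcal S_tf$ satisfies
\[
\|\mathcal S_tf\|_{C^{2,1/2}}\le
C\big(\|f\|_{C^{1,1/2}}+\|\cR f\|_{C^{0,1/2}}\big)
\]
on a fixed compact neighborhood of ${\rm supp}\,\chi$. The operator
$\mathcal S_t$ is smooth in $t$ for these norms. Now
\[
\cR(dU^2)=2|\pa_1\pa_2U|^2-2\,\pa_1^2U\cdot\pa_2^2U
\]
contains no third derivatives. Therefore
$U\mapsto\mathcal S_t\big(\chi(k_t-dU^2)\big)$ is a contraction of a
small ball of $C^{2,1/2}$ when $c$ is small. Its fixed point $U_t$ is
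smooth in $t$, satisfies the stated bound, and solves the problem where
$\chi=1$.

On the interior of that set, $X_t+U_t$ induces a smooth metric of
positive curvature. Its component along any nontangent direction solves
the Darboux equation, which is then elliptic (see \cite{HH}). Interior
regularity for this equation and for its $t$-derivatives shows that
$U_t$ is smooth in all variables.
\end{proof}

By a \emph{smooth simple bending near} a compact set we mean a simple
bending of a neighborhood of that set, defined for $0\le t\le1$ and
$C^\infty$ in all variables. The set need not be connected.

\begin{prop}\label{arcs}
Let $M\ne S$ be a compact subsurface of $S$ with smooth boundary, and
let $X_t$ be a smooth simple bending near $M$. Let $\beta$ be a finite
union of disjoint smooth arcs that meet $M$ exactly at their ends, and
transversally. Let $\ep>0$. Then there are a diffeomorphism $\Psi$ of
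$S$, equal to the identity near $M$ and moving points by less than
$\ep$, and a smooth simple bending $X_t^*$ near $M\cup\Psi(\beta)$, such
that
\[
\|X_t^*-X_t\|_{C^{2,1/2}(M)}<\ep\qquad(0\le t\le1).
\]
\end{prop}

\begin{proof}
By the isotopy extension theorem, there is a smooth family of embeddings
$Y_t:S\to\R^3$ with $Y_0=R$ and $Y_t=X_t$ near $M$. The images of the
arcs under $Y_t$ are disjoint, so the construction below can be made for
all of them at once. We describe it for one arc.

\smallskip\noindent\emph{Step 1: the length.}
Near an interior point of $\beta$, take coordinates in which $\beta$ is
the line $x_2=0$. Let $\psi(x_1)$ be a nonzero bump function. Let
$\beta_a$ be the arc obtained by replacing this piece of $\beta$ with
the graph $x_2=a\,j^{-1}\psi(x_1)\sin jx_1$. As $j\to\infty$, the length
of $Y_t(\beta_a)$ converges to
\[
l_t(a)=C_t+\frac1{2\pi}\int\!\!\int_0^{2\pi}
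\big|\pa_1Y_t(x_1,0)+a\psi(x_1)\cos\theta\;\pa_2Y_t(x_1,0)\big|
\,d\theta\,dx_1 ,
\]
where $C_t$ is the length of the unchanged part. The $a$-derivatives
converge as well, uniformly in $t$ and for bounded $a$. The function
$l_t$ is even and $l_t''>0$. Fix $\ell>\max_tl_t(0)$. For large $j$ there
is then a smooth function $a(t)>0$ such that $Y_t(\beta_{a(t)})$ has
length $\ell$ for every $t$.

Let $\alpha=\beta_{a(0)}$. For large $j$ it equals $\Psi(\beta)$ with
$\Psi$ as in the statement. Parametrize $\alpha$ by arc length, and let
$c_t:[0,\ell]\to\R^3$ be the arc length parametrization of
$Y_t(\beta_{a(t)})$. These curves are embedded and meet $X_t(M)$ only at
their ends. Moreover $c_0=R\circ\alpha$, and $c_t=X_t\circ\alpha$ near
the ends.

\smallskip\noindent\emph{Step 2: the curvature.}
Let $k_g$ be the geodesic curvature of $\alpha$. We modify $c_t$,
keeping the properties just listed, so that
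\begin{equation}\label{curv}
|c_t''(s)|>|k_g(s)| .
\end{equation}
Similar constructions appear in \cite{GHOMI} and \cite{WASEM}. Normal
curvatures do not vanish on a surface of positive curvature. So for
small $s_0$, inequality \eqref{curv} already holds near the set
\[
\Pi=\{t=0\}\cup\{s\le s_0\}\cup\{s\ge\ell-s_0\}.
\]
Put $T_t=c_t'$. For maps $T:[0,\ell]\to S^2$, the relation $|T'|>|k_g|$
is open. It is also ample: the complement of a closed disc in a plane is
connected, and its convex hull is the plane. The rectangle of the
variables $(s,t)$ retracts by deformation onto $\Pi$. Hence the field
$T_t'$ extends from a neighborhood of $\Pi$ to a field of vectors
tangent to $S^2$ at $T_t(s)$ and longer than $|k_g(s)|$.

Gromov's theorem states that an open ample first order relation
satisfies the relative, parametric, $C^0$-dense $h$-principle
(\cite[\S 2.4]{GROMOV}, \cite[Chapter 18]{EM}). It gives a smooth family
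$\widetilde T_t$ with $|\widetilde T_t'|>|k_g|$, equal to $T_t$ on $\Pi$
and uniformly as close to $T_t$ as we wish.

It remains to restore the endpoint. Fix a nonzero bump function
$\psi_0\ge0$ supported in $(0,s_0)$. On that interval replace
$\widetilde T_t=T_t$ by $(T_t+\psi_0b)/|T_t+\psi_0b|$, with $b\in\R^3$.
The derivative of the integral of this map with respect to $b$, at
$b=0$, is $\int\psi_0(I-T_t\otimes T_t)\,ds$. This matrix is positive
definite because $T_t'\ne0$ on $(0,s_0)$. If $\widetilde T_t$ is close
enough to $T_t$, a small smooth $b(t)$ with $b(0)=0$ therefore makes the
total integral equal to $\int_0^\ell T_t\,ds$ and preserves the strict
inequality. By integration we get curves of unit speed satisfying
\eqref{curv}. They are $C^1$ close to the old ones, and agree with them
near the ends and for $t=0$. We call them $c_t$ again.

\smallskip\noindent\emph{Step 3: a strip along the curve.}
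By \eqref{curv}, there is a unique unit vector $n_t\perp c_t'$ with
$c_t''\cdot n_t=k_g$ and $c_t''\cdot(c_t'\times n_t)>0$. In Fermi
coordinates along $\alpha$ we have $g=G\,ds^2+dr^2$, with $G=1$ and
$G_r=-2k_g$ on $r=0$. Consider the classical system (see \cite{HH})
\[
X_{rr}\cdot X_r=0,\qquad X_{rr}\cdot X_s=0,\qquad
X_{rr}\cdot X_{ss}=|X_{sr}|^2-\tfrac12G_{rr},
\]
with $X=c_t$ and $X_r=n_t$ on $r=0$. The vectors $X_r,X_s,X_{ss}$ are
independent there. So the system has a unique formal power series
solution in $r$, with coefficients smooth in $(s,t)$. The three
equations and the initial data give, in turn, $|X_r|^2=1$,
$X_s\cdot X_r=0$ and $|X_s|^2=G$ as formal series. By uniqueness, the
solution is the Taylor series of $Y_t$ when $s$ is near an end and when
$t=0$.

On a thin strip around $\alpha$, add to $Y_t$ the polynomial of degree
four in $r$ that makes its Taylor expansion agree with this series
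through order four. Together with $X_t$ near $M$, this defines a smooth
family $\widetilde X_t$ near $M\cup\alpha$, with $\widetilde X_0=R$. The
error $g-d\widetilde X_t^2$ vanishes near $M$ and for $t=0$, and it is
$O(r^4)$ along $\alpha$. Each $\widetilde X_t$ is injective on
$M\cup\alpha$. At the points of this set it is an immersion with
positive definite second fundamental form. By compactness, these
properties hold on a neighborhood $V$ independent of $t$.

Let $\chi$ be a cutoff function equal to $1$ near $0$. Put
$k_t=\chi(r/\tau)(g-d\widetilde X_t^2)$ on the strip and $k_t=0$
elsewhere. Then $k_0=0$ and $\|k_t\|_{C^3}=O(\tau)$. For small $\tau$,
Proposition \ref{open} gives $X_t^*=\widetilde X_t+U_t$ with $U_0=0$ and
$\|U_t\|_{C^{2,1/2}}=O(\tau)$. Near $M\cup\alpha$ these maps are
injective and induce the metric $g$.
\end{proof}

\section{Main Results}

\begin{theo}\label{slit}
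Let $S$ be an ovaloid, and let $E\subset S$ be a compact connected set
with more than one point.
\begin{enumerate}
\item Every component of $S\setminus E$ has a bending $X_t$ such that no
$X_t$ with $t>0$ is the restriction of an isometry of $\R^3$. The second
fundamental form of $X_t$ is $h+O(t)$, uniformly on the component.
\item If $E$ is a regular $C^\infty$ simple arc, this bending can be
chosen simple.
\end{enumerate}
\end{theo}

The arc may be as short as we like. The next theorem shows that no set
of zero length has the same effect.

\begin{theo}\label{null}
Let $S$ be an ovaloid, and let $E\subset S$ be a compact set of zero
length. Every injective $C^2$ isometric immersion
$X:S\setminus E\to\R^3$ is the restriction of an isometry of $\R^3$.
\end{theo}

\begin{theo}\label{cantor}
Every nonempty open subset of an ovaloid $S$ contains a Cantor set $E$
of Hausdorff dimension one such that $S\setminus E$ has a nontrivial
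simple bending.
\end{theo}

\begin{rem}
Injectivity is needed in Theorem \ref{null}. In terms of the latitude
$\theta$ and longitude $\varphi$ on the unit sphere, the classical maps
\[
\Big(a\cos\theta\cos\frac\varphi a,\ a\cos\theta\sin\frac\varphi a,\
\int_0^\theta\sqrt{1-a^2\sin^2u}\,du\Big),\qquad 0<a\le1,
\]
are isometric. They bend the sphere slit from pole to pole. For $a=1/2$
we get a two-to-one isometric immersion of the sphere minus its poles.
\end{rem}

\begin{rem}
For an irregular slit, we do not claim that the bending of Theorem
\ref{slit} is simple. In Theorem \ref{cantor}, we claim no bound on the
maps $X_t$ or on their principal curvatures near $E$.
\end{rem}

We first deduce a complete answer for simply connected domains, and then
prove the three theorems.

\begin{theo}
A simply connected domain in an ovaloid has a nontrivial bending if and
only if its complement has more than one point.
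\end{theo}

\begin{proof}
The complement is connected, so the condition is sufficient by Theorem
\ref{slit}. Conversely, let $X$ be an isometric immersion of
$S\setminus\{p\}$. It extends continuously to $p$. By Theorem
\ref{null}, it is enough to show that $X$ is injective outside a
countable compact set. Every critical point of a height function
$e\cdot X$, $|e|=1$, in $S\setminus\{p\}$ is a nondegenerate extremum.

Suppose that no height function attains its minimum at $p$. Then the
Gauss map of $X$ is onto. It is a local diffeomorphism of total area
$4\pi$, so it is also injective. Each point of $S\setminus\{p\}$ is thus
the only minimum point of some height function, and $X$ is injective.

Suppose now that $e\cdot X$ attains its minimum at $p$. The set $E$ of
its minimum points is compact and countable. On the connected surface
$S\setminus E$, this function has compact superlevel sets at all levels
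above the minimum, and it has no saddle. By Morse theory it has one
maximum, and its other level sets are single circles. Their images are
plane curves of nonvanishing curvature. They have rotation index $\pm1$,
as they do near the maximum, and so they are simple. Hence $X$ is
injective on $S\setminus E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slit}]
The components of $S\setminus E$ are simply connected. Part 1 therefore
follows from Propositions \ref{rough} and \ref{GC}.

For part 2, let $E=\gamma$ and use the notation of \eqref{frame}. We
choose a jump that pulls the lips apart. Let $e_1=(1,0,0)$, so that
$y\times e_1=(0,y_3,-y_2)$. Since $\omega_2\ne0$, we can set
\[
v^0=\sigma^4\,(0,\,1,\,\omega_3/\omega_2).
\]
We define $y^0$ and $\delta^0$ by
\begin{equation}\label{model}
(v^0)'+\omega\times v^0=y^0\times e_1,\qquad
(y^0)'+\omega\times y^0=\delta^0,\qquad \delta^0_3=0 .
\end{equation}
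This is possible because the first component of
$(v^0)'+\omega\times v^0$ is zero. The first equation determines $y_2^0$
and $y_3^0$, which are $O(\sigma^3)$. The condition $\delta_3^0=0$ reads
$(y_3^0)'+\omega_1y_2^0-\omega_2y_1^0=0$, and it determines
$y_1^0=O(\sigma^2)$. Thus $\delta^0\in\cJ$. Equations \eqref{model} say
that $(\Phi y^0)'=\Phi\delta^0$ and $(\Phi v^0)'=\Phi y^0\times T$. As
$y^0$ and $v^0$ vanish at both ends, integration by parts gives
$\Lambda\delta^0=0$.

Let $Q_t$, $t\ge0$, be given by Proposition \ref{jump}, and let $X_t$ be
the corresponding bending of $S\setminus\gamma$. For small $t>0$ the
jump of $Q_t$ is not zero, so $Q_t\not\equiv0$. We have
$h_{Q_t}=h+O(t)$, and $S\setminus\gamma$ has finite inner diameter.
Hence
\begin{equation}\label{close}
|X_t-R|+|dX_t-dR|\le Ct .
\end{equation}
Since $Q_t$ is continuous up to each lip, $X_t$ has $C^2$ extensions
$X_\pm$ to the two lips. These extensions, and their Darboux frames
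$\Phi_\pm$, agree at the ends of $\gamma$. We have
$\Phi_\pm'=\Phi_\pm\widehat\omega_\pm$ with $\omega_\pm=\omega+O(t)$.
The geodesic curvature is intrinsic, and the jump of $\rho$ is
$O(t^2\sigma)$. So $\delta=\omega_+-\omega_-$ satisfies
\[
\delta=t\delta^0+O(t^2\sigma),\qquad\delta_3=0 .
\]

We now estimate the gap $v=\Phi_-^{-1}(X_+-X_-)$ for $0\le s\le\ell/2$.
With $\Theta=\Phi_-^{-1}\Phi_+$, we have $\Theta(0)=I$, $v(0)=0$ and
\[
\Theta'=[\Theta,\widehat\omega_-]+\Theta\widehat\delta,\qquad
v'+\omega_-\times v=(\Theta-I)e_1 .
\]
Let $y$ solve $y'+\omega_-\times y=\delta$ with $y(0)=0$. Gronwall's
inequality gives first $\Theta-I=O(ts^2)$ and then
$\Theta-I-\widehat y=O(t^2s^4)$. Put $\widetilde y=y-ty^0$ and
$\widetilde v=v-tv^0$. By \eqref{model},
\begin{align*}
\widetilde y\,'+\omega_-\times\widetilde y&=(\delta-t\delta^0)+O(t^2s^2),\\
\widetilde v\,'+\omega_-\times\widetilde v&=
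(0,\widetilde y_3,-\widetilde y_2)+O(t^2s^4).
\end{align*}
The first equation gives $\widetilde y=O(t^2s^2)$. Its third component
then gives $\widetilde y_3=O(t^2s^3)$. The second equation gives
$\widetilde v=O(t^2s^3)$. Its first two components then give
$\widetilde v_1,\widetilde v_2=O(t^2s^4)$. The same argument applies
from the other end. Consequently $v_1=O(t^2\sigma^4)$ and
$v_2=t\sigma^4+O(t^2\sigma^4)$. For small $t$ we obtain
\begin{equation}\label{gap}
|v_1|\le v_2\qquad\mbox{on }[0,\ell].
\end{equation}

Suppose that $X_{t_i}(x_i)=X_{t_i}(x_i')$, with $x_i\ne x_i'$ and
$t_i\to0^+$. By \eqref{close}, we may assume that $x_i$ and $x_i'$
converge to the same point. Join them by a segment in coordinates near
that point, using $(s,r)$ if the point is on $\gamma$. For large $i$,
estimate \eqref{close} shows that the segment must cross $\gamma$, at
some point $\gamma(s_i)$. Label the points so that $x_i$ is on the side
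$r>0$. Then $x_i-x_i'=(a_i,b_i)$ with $b_i>0$. Integrate $dX_{t_i}$
along the two parts of the segment and apply $\Phi_-(s_i)^{-1}$. This
gives
\[
0=(a_i,b_i,0)+v(s_i)+o(|a_i|+b_i).
\]
By the second component, both $b_i$ and $v_2(s_i)$ are $o(|a_i|+b_i)$.
By \eqref{gap} and the first component, so is $a_i$. This is a
contradiction. Hence $X_t$ is injective for all small $t\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{null}]
We will use the following observation. Removing a compact set of zero
length from a smooth closed surface leaves it connected and does not
change inner distances. Indeed, almost every nearby curve parallel to a
given shortest arc misses the set.

In particular, $X$ extends to a $1$-Lipschitz map $S\to\R^3$. Put
$\Sigma=X(S)$ and $E'=X(E)$. The set $E'$ has zero length. So does
$X^{-1}(E')$, because $X$ is locally bi-Lipschitz outside $E$. We may
therefore replace $E$ by $X^{-1}(E')$. Then $X$ embeds $S\setminus E$
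properly in $\R^3\setminus E'$. Its image $\Sigma\setminus E'$ is a
connected surface of positive curvature, and it is dense in $\Sigma$.

By connectedness, the points just off this surface on its convex side
all belong to one component $\cO$ of $\R^3\setminus\Sigma$. The points
just off the other side do not belong to $\cO$, since the winding number
of $X:S\to\R^3$ about a point changes by one across the surface. Near a
point of $\Sigma\setminus E'$, the set $\ov\cO$ is thus the region above
the graph of a strictly convex function. It follows that
\begin{equation}\label{seg}
\mbox{no open segment contained in $\ov\cO$ meets $\Sigma\setminus E'$.}
\end{equation}

We prove that $\ov\cO$ is convex by adapting Tietze's argument
\cite{TIETZE}. Let $a_0,b\in\cO$. The radial projection of $E'$ from
$a_0$ has zero length. By Crofton's formula, almost every plane through
$a_0$ misses $E'$. So there is a polygonal path $a_0,a_1,\dots,a_k$ in
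$\cO$, with $a_k$ arbitrarily close to $b$, such that each triangle
$a_0a_ia_{i+1}$ misses $E'$. Assume that $[a_0,a_i]\subset\cO$, and let
$a$ move from $a_i$ to $a_{i+1}$. A first segment $[a_0,a]$ not
contained in $\cO$ would lie in $\ov\cO$ and have an interior point on
$\Sigma\setminus E'$. This is excluded by \eqref{seg}. By induction
$[a_0,a_k]\subset\cO$, and so $\ov\cO$ is convex. Its boundary lies in
$\Sigma$ and contains $\Sigma\setminus E'$, so it equals $\Sigma$. Thus
$\Sigma$ is a closed convex surface.

The inverse of $X$ on $\Sigma\setminus E'$ preserves the lengths of
curves. The surface $\Sigma$ is bi-Lipschitz equivalent to a round
sphere. By the observation above, this inverse is Lipschitz, and it
extends to a Lipschitz inverse of $X:S\to\Sigma$. A shortest arc of
$\Sigma$, parametrized by arc length, lies in $E'$ only for a null set
of parameters. Its image under $X^{-1}$ therefore has the same length.
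Since $X$ does not increase lengths either, it is an isometry between
the inner metrics of $S$ and $\Sigma$. By Pogorelov's theorem
\cite[Chapter III]{POGO}, an isometry between closed convex surfaces is
the restriction of an isometry of $\R^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cantor}]
Choose a small smooth open disc $D$, with closure in the given open set,
and a unit vector $e$ with $e\cdot N<0$ on $\ov D$. By convexity,
$R(x)+\tau e\notin S$ for $x\in\ov D$ and $\tau>0$. We construct compact
sets $M_k$ and smooth simple bendings $X^k_t$ near $M_k$. The complement
of $M_k$ will consist of finitely many smooth open discs in $D$ with
disjoint closures, which we call holes. We start with $M_0=S\setminus D$
and $X_t^0=R$.

Suppose that $M_k$ and $X_t^k$ are given. By compactness, there is
$\eta_k\in(0,1)$ such that every map within $\eta_k$ of some $X_t^k$ in
$C^{2,1/2}(M_k)$ is injective on $M_k$. Put
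$\ep_k=2^{-k-1}\min(\eta_0,\dots,\eta_k)$.

Identify the closure of each hole with $\ov\D$ by a diffeomorphism. For
an integer $n\ge3$, let $\Delta$ be the union of the discs
$\{|x|\le1-1/n\}$ in all the holes. Let $\beta$ consist of $n$ equally
spaced radial segments across each of the remaining annuli. The
complement of $M_k\cup\Delta\cup\beta$ has at most $C_kn$ components,
which we call cells. Each has diameter at most $C_k/n$, where $C_k$ does
not depend on $n$. Fix $n$ so large that the diameters $d_i$ of the
cells satisfy
\begin{equation}\label{diam}
\max_id_i<\frac1{k+1},\qquad\sum_id_i^{\,1+1/(k+1)}<1 .
\end{equation}

We first extend the bending to $\Delta$ by lifting these discs out of
the way. Take a small $t_1>0$ and a smooth function
$\vartheta:[0,1]\to[0,1]$ with $\vartheta=0$ on $[0,t_1]$ and
$|\vartheta(t)-t|\le2t_1$. Take a smooth function $\tau\ge0$ with
$\tau(0)=0$ that equals a constant $\tau_1>2\,{\rm diam}\,S+2$ for
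$t\ge t_1$. Consider the family
\[
X^k_{\vartheta(t)}\quad\mbox{near }M_k,\qquad
R+\tau(t)e\quad\mbox{near }\Delta .
\]
It is injective for $t\le t_1$ by the choice of $e$, and for $t\ge t_1$
if $\tau_1$ is large. So it is a smooth simple bending near
$M_k\cup\Delta$. For small $t_1$ it is within $\ep_k/2$ of $X_t^k$ in
$C^{2,1/2}(M_k)$.

Apply Proposition \ref{arcs} to this family and to $\beta$. Take the
error less than $\ep_k/2$, and so small that the images of the cells
under $\Psi$ still satisfy \eqref{diam}. We obtain a smooth simple
bending $X_t^{k+1}$ near $M_k\cup\Delta\cup\Psi(\beta)$ with
\[
\|X_t^{k+1}-X_t^k\|_{C^{2,1/2}(M_k)}<\ep_k\qquad(0\le t\le1).
\]
In each new cell choose a relatively compact smooth disc, so large that
$X_t^{k+1}$ is defined near the complement $M_{k+1}$ of these discs.
Then $M_k$ lies in the interior of $M_{k+1}$. This completes the
induction.

Let $E=S\setminus\bigcup_kM_k$. Every hole contains the closures of at
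least three holes of the next generation, and the diameters tend to
zero. Hence $E$ is a Cantor set. By \eqref{diam}, its Hausdorff
dimension is at most one.

On each $M_j$, the maps $X_t^k$ converge in $C^{2,1/2}$, uniformly in
$t$. The limits $X_t$ are isometric immersions of $S\setminus E$ with
$X_0=R$. They are smooth by the regularity argument in Proposition
\ref{open}. They are injective because $\sum_{k\ge j}\ep_k\le\eta_j$ for
every $j$. At $t=1$, the first step translates $\Delta$ by more than
$2\,{\rm diam}\,S+2$ and fixes $M_0$. All subsequent changes on these
two sets add up to at most $1$. So the image of $X_1$ has larger
diameter than $S$, and the bending is not trivial. Finally, Theorem
\ref{null} shows that $E$ does not have zero length. Its dimension is
therefore exactly one.
\end{proof}

\end{document}
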